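\documentclass{amsart}
\usepackage[margin=1.5in]{geometry}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[non-compressed-cites]{amsrefs}
\usepackage{enumitem}
\usepackage{mathtools}
\usepackage{microtype}
\usepackage{hyperref}

\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\del}{\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\bfi}{\mathbf{i}}
\newcommand{\bfj}{\mathbf{j}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\hg}{\hat{g}}
\renewcommand{\O}{\mathcal{O}}
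\renewcommand{\epsilon}{\varepsilon}
\newcommand\inner[2]{\langle #1, #2 \rangle}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Stable Type II singularities of Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
    We construct closed five-manifolds carrying open sets of Riemannian metrics whose Ricci flows develop Type II singularities. For each of these flows the curvature blows up at the rate $(T-t)^{-41/32}$, and the only singularity model is the product of the Eguchi--Hanson metric with a line. Thus the first singularity of a generic Ricci flow need not be of Type I, and need not be modelled on any smooth shrinking soliton.
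\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A Ricci flow on a closed manifold which becomes singular at a time $T<\infty$ is of \emph{Type I} if $(T-t)\max|{\Rm}|$ stays bounded, and of \emph{Type II} otherwise. Type I singularities are modelled on smooth shrinking solitons \cite{emt}. At a Type II singularity the curvature concentrates below the parabolic scale, and one expects to see steady solitons, including Ricci-flat ones.

A main purpose of the stability theory of solitons is to decide which of them appear in a \emph{generic} flow. For mean curvature flow of surfaces, unstable shrinkers can be perturbed away \cites{cm-generic,ccms}, and so can degenerate neckpinches \cite{szekelyhidi-mcf}. It is natural to hope that Ricci flow behaves in the same way, so that a small perturbation of the initial metric always makes the first singularity Type I. We show in this paper that this is false.

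Let us first recall what is known. Among Type I singularities, Kim and Ozuch \cite{kim-ozuch} proved that those modelled on the four-dimensional FIK shrinker form from an open set of initial metrics, using the spectral analysis of Naff and Ozuch \cite{naff-ozuch-fik}. Among steady solitons, Deruelle \cite{deruelle-stability} proved stability of the Bryant soliton, and Law \cite{law} recently proved strict linear stability of Appleton's four-dimensional solitons \cite{appleton}. However, stability of a steady soliton does not make a singularity modelled on it stable. The rotationally symmetric Type II singularities of Gu--Zhu \cite{gu-zhu} and Angenent--Isenberg--Knopf \cite{aik} are threshold phenomena. Appleton's Eguchi--Hanson singularities \cite{appleton-eh} occur in a class of $U(2)$-invariant metrics on a noncompact manifold, and Stolarski's examples \cite{stolarski} are specially tuned doubly warped products. Li, Tian and Zhu \cite{li-tian-zhu} found Fano manifolds on which every K\"ahler--Ricci flow in the anticanonical class is of Type II, but their result does not address non-K\"ahler perturbations. To our knowledge, no Type II singularity on a closed manifold was known to survive all small perturbations of the initial metric.

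We now describe our examples. Regard $\Sph^5$ as the unit sphere in $\HH \times \C$. For an integer $N>1$ coprime to $10$, let $\Gamma_N \cong \Z_{2N}$ be the group generated by
\begin{align} \label{eq:Gamma}
    (z_1,z_2) \mapsto \big(z_1 e^{5\pi \bfk/N},\, e^{4\pi i/N} z_2\big).
\end{align}
The orbifold $\Sph^5/\Gamma_N$ is singular along one circle, with transverse model $\R^4/\Z_2$. In \S\ref{subsec:manifolds} we resolve this circle by a twisted family of copies of $T^*\Sph^2$. The result is a smooth closed five-manifold $M_N$ with fundamental group $\Z_N$.

By a \emph{singularity model} we mean a complete, nonflat, smooth pointed limit of parabolic rescalings of the flow at times $t_i \to T$. Our main result is the following.

\begin{theorem} \label{thm:main}
    For every sufficiently large $N$ coprime to $10$, there is a nonempty set $\calU$ of smooth Riemannian metrics on $M_N$, open in the $C^4$ topology, with the following property. Every maximal Ricci flow $(G(t))_{t \in [0,T)}$ with $G(0) \in \calU$ has $T<\infty$, and:
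    \begin{enumerate}[label=(\alph*)]
        \item $(T-t)^{41/32} \max|{\Rm}_{G(t)}|$ has a finite positive limit as $t \to T$, while $(T-t) \max|{\Ric}_{G(t)}|$ is bounded. In particular, the singularity is of Type II.
        \item The metrics $G(t)/(8(T-t))$ converge to the round orbifold $\Sph^5/\Gamma_N$ in the Gromov--Hausdorff sense, and smoothly modulo diffeomorphisms away from its singular circle.
        \item Up to scaling, the only singularity model is the product of the Eguchi--Hanson metric with a line. It is obtained by rescaling at the maxima of the curvature.
    \end{enumerate}
\end{theorem}

No symmetry is imposed on the metrics in $\calU$. We therefore obtain:

\begin{corollary} \label{cor:not-generic}
    There are infinitely many closed five-manifolds on which the metrics whose first singularity is of Type I are not dense, in the $C^\infty$ topology, among the metrics that become singular. The same holds for the metrics whose first singularity has a smooth shrinking soliton among its singularity models.
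\end{corollary}

Part (b) also shows that the codimension four singularities which Bamler's theory \cite{bamler} allows in parabolic blowups cannot be removed by perturbation.

\begin{remark}
    We prove Theorem \ref{thm:main} in dimension five only, and the lower bound on $N$ is not explicit. The mechanism needs a singular set of positive dimension, so it is not available in dimension four. There, Deruelle and Ozuch \cite{deruelle-ozuch} conjecture that spherical orbifolds do not form by bubbling off Ricci-flat ALE spaces. Theorem \ref{thm:main} shows that the five-dimensional analogue of their conjecture fails on an open set.
\end{remark}

The mechanism can be described formally as follows. An Eguchi--Hanson metric asymptotic to an oriented $\R^4/\Z_2$ is specified by a nonzero vector $\zeta \in \R^3$, up to sign, whose length is the square of its scale. If the metric with parameter $\zeta(x)$ is inserted at each point $x$ of the singular circle, the normalized flow formally reduces to
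\begin{align} \label{eq:formal}
    \del_\tau \zeta = \del_x^2 \zeta + 4\zeta.
\end{align}
Constant solutions grow, in agreement with the instability found in \cite{deruelle-ozuch}. But the topology of $M_N$ imposes a twisted periodicity on $\zeta$, for which the lowest Fourier mode has frequency $5/2$. This mode vanishes nowhere and decays like $e^{-9\tau/4}$. The bubble is thereby forced to shrink faster than the manifold.

Equation \eqref{eq:formal} is only a guide and is not used in the proof. The main difficulty is that the Eguchi--Hanson deformations give infinitely many modes which evolve very slowly on the time scale of the bubble. We control all but two of them by an energy inequality whose strength grows with $N$, and the remaining two by modulation. It is important that the frequency $5/2$ is just above the threshold $2$: perturbations of the round orbifold then decay faster than the cube of the bubble scale, and can be treated as errors.

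Several ingredients have precedents. Parabolic gluing of Eguchi--Hanson metrics, by means of Liouville theorems, is due to Brendle and Kapouleas \cite{brendle-kapouleas} and was developed in \cite{deruelle-ozuch}. Families of Eguchi--Hanson metrics along a singular stratum, including families defined only up to sign, appear in Joyce and Karigiannis \cite{joyce-karigiannis}. The threshold frequency $2$ corresponds to the obstruction of Gauntlett, Martelli, Sparks and Yau \cite{gmsy} to Sasaki--Einstein metrics on certain Brieskorn links; see Remark \ref{rem:brieskorn}. As in \cite{law}, we treat separately the tensors which are invariant under a circle action and those which are not, and we use a Weitzenb\"ock formula for the latter.

The paper is organized as follows.

In \S\ref{sec:EH}, we collect identities for the Eguchi--Hanson metric, a Weitzenb\"ock inequality, and a Liouville theorem.

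In \S\ref{sec:approx}, we construct the manifolds $M_N$ and an explicit family of approximate solutions, and we compute the rate at which the bubble shrinks.

In \S\ref{sec:charged}, we prove a stability inequality which controls tensors that are not invariant under the circle action.

In \S\ref{sec:neutral}, we prove a weighted estimate for invariant solutions of the linearized equation.

In \S\ref{sec:modulated}, we combine these estimates to control a modulated Ricci--DeTurck flow for all time.

In \S\ref{sec:conclusion}, we return to Ricci flow and prove Theorem \ref{thm:main}.

\section{The Eguchi--Hanson metric} \label{sec:EH}

Throughout, $\Delta = \tr \nabla^2$, and $\Rm(h)$ denotes the action of the curvature on symmetric $2$-tensors, with the sign for which $\Rm(g) = \Ric$. For $1$-forms we write $\alpha\beta = \frac12(\alpha \otimes \beta + \beta \otimes \alpha)$. For a compactly supported symmetric $2$-tensor $u$, set
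\begin{align}
    \calE[u] = \int \left( |\nabla u|^2 - 2\inner{\Rm(u)}{u} \right).
\end{align}

\subsection{The metric and its deformations} \label{subsec:EH-metric}

Identify $SO(3)$ with the unit quaternions modulo $\pm 1$, and write $q^{-1}dq = \sigma_1 \bfi + \sigma_2 \bfj + \sigma_3 \bfk$. Then $d\sigma_1 = -2\sigma_2 \wedge \sigma_3$, and cyclically. Let $X_1,X_2,X_3$ be the dual left-invariant vector fields.

Let $Z \cong T^*\Sph^2$ be obtained from $[0,\infty) \times SO(3)$, with radial coordinate $r$, by collapsing the orbits of $X_1$ in $\{r=0\}$. The smooth structure is that of a plane bundle over the sphere $B = \{r=0\}$, with fibre norm $r^2$. The forms $r^2\sigma_a$ and the vector fields $r^2 X_a$, $a=2,3$, are smooth on $Z$. For $\epsilon>0$, put
\begin{align}
    b = (r^4+\epsilon^4)^{1/4}, \qquad Q = \frac{r^2}{b^2}, \qquad m = \frac{\epsilon^4}{b^4} = 1-Q^2.
\end{align}
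The Eguchi--Hanson metric of scale $\epsilon$ is
\begin{align}
    g_\epsilon = Q(dr^2 + r^2\sigma_1^2) + b^2(\sigma_2^2+\sigma_3^2).
\end{align}
Away from $B$ it has the orthonormal coframe
\begin{align}
    e^0 = \frac{db}{Q}, \qquad e^1 = bQ\sigma_1, \qquad e^2 = b\sigma_2, \qquad e^3 = b\sigma_3,
\end{align}
and its volume element is $b^3 \, db \, \sigma_1 \wedge \sigma_2 \wedge \sigma_3$. Using primes for derivatives with respect to radial arclength, we have
\begin{align} \label{eq:EH-ODE}
    b' = Q, \qquad bQ' = 2m, \qquad (bQ)' = 1+m.
\end{align}

Write $e^{ij} = e^i \wedge e^j$. By \eqref{eq:EH-ODE}, the forms
\begin{align}
    \omega_1 = e^{01}-e^{23}, \qquad \omega_2 = e^{02}-e^{31}, \qquad \omega_3 = e^{03}-e^{12}
\end{align}
are closed. They give the hyperk\"ahler structure, and we orient $Z$ so that they are self-dual. Thus $\Ric = 0$ and $W^+=0$. The form $\eta_0 = m(e^{01}+e^{23})$ is closed and anti-self-dual, and has nonzero integral over $B$.

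Every trace-free symmetric $2$-tensor is uniquely a sum $\sum_a \omega_a \circ \eta_a$ with $\eta_a$ anti-self-dual, where $2$-forms are composed as endomorphisms. Under this identification, $-(\Delta + 2\Rm)$ is the Hodge Laplacian on each $\eta_a$. Up to sign and order, the tensors $\omega_a \circ \eta_0$ are
\begin{equation} \label{eq:o-defn}
\begin{gathered}
    o_1 = m\left( -(e^0)^2 - (e^1)^2 + (e^2)^2 + (e^3)^2 \right), \\
    o_2 = 2m(e^0e^2 + e^1e^3), \qquad o_3 = 2m(e^0e^3 - e^1e^2).
\end{gathered}
\end{equation}
They are smooth, trace-free, divergence-free, and annihilated by $\Delta + 2\Rm$. Moreover $\inner{o_i}{o_j} = 4m^2\delta_{ij}$ and $o_i \circ o_i = m^2 g_\epsilon$.

Right multiplication by $\bfk$ is an isometry of $(Z,g_\epsilon)$ which changes the signs of $\sigma_1$ and $\sigma_2$. It fixes $o_1$ and $o_3$, and changes the sign of $o_2$.

\begin{lemma} \label{lem:EH-identities}
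    Let $V = QX_3$ and $\varphi = b^2/2$. Then
    \begin{gather}
        \tfrac12 \epsilon \del_\epsilon g_\epsilon = o_1, \qquad \nabla^2\varphi = g_\epsilon - o_1, \qquad \Delta b^{-1} = -(1+3m)b^{-3}, \label{eq:EH-1} \\
        \Lie_V g_\epsilon = 2o_3, \qquad \Lie_V^2 g_\epsilon = 8m\left( m(e^0)^2 + (e^1)^2 - Q^2(e^2)^2 \right), \label{eq:EH-2} \\
        \Rm(\cdot,\nabla\varphi,\nabla\varphi,\cdot) = 2mQ^2\left( 2(e^1)^2 - (e^2)^2 - (e^3)^2 \right). \label{eq:EH-3}
    \end{gather}
    Moreover, every compactly supported Lipschitz function $f$ satisfies
    \begin{align} \label{eq:hardy}
        \int_Z b^{-2}f^2 \leq \int_Z |\nabla f|^2.
    \end{align}
\end{lemma}
\begin{proof}
    At fixed $r$ we have $\frac12 \epsilon\del_\epsilon \log b^2 = m$ and $\frac12\epsilon\del_\epsilon \log Q = -m$, which gives the first identity. Since $\varphi' = bQ$, the eigenvalues of $\nabla^2\varphi$ are $1+m,1+m,1-m,1-m$. Also $\Delta b^{-1} = b^{-3}\del_b(b^3Q^2 \del_b b^{-1})$. This proves \eqref{eq:EH-1}.

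    The identities \eqref{eq:EH-2} follow from $Vb=0$ and
    \begin{align*}
        \Lie_V\sigma_1 = 2Q\sigma_2, \qquad \Lie_V\sigma_2 = -2Q\sigma_1, \qquad \Lie_V\sigma_3 = dQ = 2mb^{-1}e^0.
    \end{align*}
    The radial sectional curvatures are $-(bQ)''/(bQ) = 4m/b^2$ and $-b''/b = -2m/b^2$, which gives \eqref{eq:EH-3}. Finally, \eqref{eq:hardy} holds because $b^{-1}$ is a positive supersolution of $-\Delta - b^{-2}$.
\end{proof}

\subsection{A Weitzenb\"ock inequality}

The next lemma is a form of the four-dimensional Weitzenb\"ock formula used in \cite{naff-ozuch-kahler} and \cite{law}.

\begin{lemma} \label{lem:weitzenbock}
    There is a universal constant $C$ such that every compactly supported symmetric $2$-tensor $u$ on an oriented Riemannian four-manifold satisfies
    \begin{align*}
        \calE[u] \geq -C\int \left( |W^+| + |{\Ric}| \right)|u|^2.
    \end{align*}
\end{lemma}
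\begin{proof}
    The Weyl tensor annihilates the metric. Hence the trace part of $u$ contributes a nonnegative gradient term and terms bounded by $C|{\Ric}||u|^2$, and we may assume that $u$ is trace-free.

    View $u \in \Lambda^- \otimes \Lambda^+$ as an anti-self-dual form with values in $\Lambda^+$. By the Bochner formula, $\int (|du|^2 + |\delta u|^2)$ equals $\int |\nabla u|^2$ plus a term linear in the curvature. The curvature of $\Lambda^+$ does not involve $W^-$, so $W^-$ enters this term only through the operator $-2W^-$ on the factor $\Lambda^-$. It enters $-2\Rm(u)$ in exactly the same way. The difference between $\calE[u]$ and $\int (|du|^2+|\delta u|^2) \geq 0$ therefore involves only $W^+$ and $\Ric$.
\end{proof}

\subsection{A Liouville theorem}

A result of the following kind was first proved in \cite{brendle-kapouleas}. We give a short proof of the version we need.

\begin{lemma} \label{lem:liouville}
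    Let $H(t)$, $t \leq 0$, be symmetric $2$-tensors on $(Z \times \R, g_1 + dy^2)$, independent of $y$, such that
    \begin{align*}
        \del_t H = \Delta H + 2\Rm(H), \qquad |H| \leq b^{-1}.
    \end{align*}
    Then $H$ is a linear combination of $o_1,o_2,o_3$ with constant coefficients.
\end{lemma}
\begin{proof}
    The heat kernel of $Z$ is bounded by $Ct^{-2}$, and $b^{-1} \in L^5(Z)$. Hence a nonnegative ancient subsolution of the heat equation which is bounded by $Cb^{-1}$ vanishes. By Kato's inequality, the same holds for functions and $1$-forms solving $\del_t = \Delta$. This applies to the components of $H$ involving $dy$, and to the trace of the remaining part.

    Thus $H = \sum_a \omega_a \circ \eta_a$, where each $\eta = \eta_a$ is an anti-self-dual solution of the Hodge heat equation with $|\eta| \leq Cb^{-1}$. Interior estimates give $|\nabla\eta| \leq Cb^{-1}$. Since $\Ric = 0$, the $1$-form $\star d\eta$ solves $\del_t = \Delta$, so it vanishes. Therefore $\eta$ is closed, coclosed, and independent of $t$. After subtracting a multiple of $\eta_0$, we may write $\eta = d\alpha$. It remains to show that then $\eta=0$.

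    Let $f(R) = \int_{\{b \leq R\}} |\eta|^2$ and $\Sigma_R = \{b=R\}$. After scaling by $R^{-1}$, the hypersurface $\Sigma_R$ converges smoothly to the unit round $\mathbb{RP}^3$, on which the nonzero eigenvalues of $\star d$ have absolute value at least $2$. The restriction of $\eta$ to $\Sigma_R$ has squared norm $\frac12|\eta|^2$. Using $\eta \wedge \eta = -|\eta|^2 \, \mathrm{dvol}$, we get for large $R$
    \begin{align*}
        f(R) = \left| \int_{\Sigma_R} \alpha \wedge d\alpha \right| \leq (1+o(1))\frac{R}{4} \int_{\Sigma_R} |\eta|^2 \leq \frac{R}{3} \frac{df}{dR}.
    \end{align*}
    So $R^{-3}f(R)$ is eventually nondecreasing. As $f(R) \leq CR^2$, it follows that $f \equiv 0$.
\end{proof}

\section{The approximate solutions} \label{sec:approx}

For the rest of the paper, $\nu = 5/4$.

\subsection{The manifolds} \label{subsec:manifolds}

Let $\Z_2$ act on $\Sph^5 \subset \HH \times \C$ by $(z_1,z_2) \mapsto (-z_1,z_2)$. Consider the mapping torus obtained from $\{r<1\} \times \R \subset Z \times \R$ by the identification
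\begin{align} \label{eq:mapping-torus}
    (r,q,x+2\pi) \sim (r,q\bfk,x).
\end{align}
Since $e^{2\pi\nu\bfk} = \bfk$, the map
\begin{align} \label{eq:gluing-map}
    (r,q,x) \mapsto \big( r\, q e^{\nu x\bfk}, \ \sqrt{1-r^2}\, e^{ix} \big)
\end{align}
identifies the subset $\{0<r<1\}$ with $\{z_1 \neq 0, \, z_2 \neq 0\}/\Z_2$. Let $M$ be the closed five-manifold obtained by gluing the mapping torus to $\{z_1 \neq 0\}/\Z_2$ along this map. We extend $r$ to $M$ by $r=|z_1|$.

The manifold $M$ is simply connected by van Kampen's theorem. Indeed, the nontrivial loop in $SO(3)$ contracts in $Z$, and the loop around the mapping torus contracts near $\{z_2=0\}$.

Translation in $x$ extends to an action of $\R/4\pi\Z$ on $M$, given on $\{z_1 \neq 0\}/\Z_2$ by $(z_1,z_2) \mapsto (z_1e^{\nu\theta\bfk}, e^{i\theta}z_2)$. Let $\xi = \del_x$ be its generator. A tensor $h$ is called \emph{invariant} if $\Lie_\xi h = 0$.

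Let $N$ be coprime to $10$, and let $\Z_N$ be the subgroup generated by $\theta = 4\pi/N$. It acts freely. On $\{r<1\}$, this is because $N$ is odd, so that no nontrivial element fixes $x$ modulo $2\pi$. On $\{r=1\}$, it is because $e^{5\pi l\bfk/N} = \pm 1$ only if $N$ divides $l$. We define
\begin{align}
    M_N = M/\Z_N.
\end{align}
Note that $(\Sph^5/\Z_2)/\Z_N = \Sph^5/\Gamma_N$. We will work on the fixed manifold $M$, and regard metrics on $M_N$ as $\Z_N$-invariant metrics on $M$.

\subsection{The ansatz}

Fix a smooth cutoff function $\chi(r)$ which equals $1$ for $r \leq 1/4$ and $0$ for $r \geq 1/2$. For small $\epsilon>0$, extend the functions and the vector field of \S\ref{subsec:EH-metric} to $M$ by
\begin{align}
    b = (r^4 + \epsilon^4\chi)^{1/4}, \qquad Q = \frac{r^2}{b^2}, \qquad m = \frac{\epsilon^4}{b^4}, \qquad V = QX_3.
\end{align}
Then $\epsilon \leq b \leq 1$. Define
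\begin{align} \label{eq:ansatz}
    \hg = \hg_\epsilon = Q(dr^2 + r^2\sigma_1^2) + b^2\left( \sigma_2^2 + (\sigma_3 + \nu Q\,dx)^2 \right) + \frac{(b\,db)^2}{1-b^2} + (1-b^2)\,dx^2.
\end{align}
This expression is compatible with \eqref{eq:mapping-torus}, and it is smooth along $\{r=0\}$ because $b^2Q\sigma_3 = r^2\sigma_3$ is. Where $b=r$, it is the pullback of the unit round metric by \eqref{eq:gluing-map}, and $V = X_3$ is a Killing field. So $\hg$ is a smooth invariant metric on $M$, and $V$ is a smooth invariant vector field. We put $D = \frac12\epsilon\del_\epsilon\hg_\epsilon$.

From now on, norms, integrals, covariant derivatives and curvature refer to $\hg$ unless stated otherwise, and $c,C$ are positive constants independent of $\epsilon$ and $N$. For a tensor $P$ depending on $\epsilon$, the notation $P = \O(f)$ means that $|\nabla^j P| \leq C_j fb^{-j}$ for all $j \geq 0$.

We call $\{r \leq 1/4\}$ the \emph{inner region}. There we regard $g_\epsilon$ and the $o_i$ as tensors on $Z \times \R$ by pullback. The tensors $g_\epsilon,o_1,o_3$ descend to $M$. The slices $\{x = \text{const.}\}$ have induced metric, lapse, unit normal and second fundamental form
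\begin{equation} \label{eq:slices}
\begin{gathered}
    \gamma = g_\epsilon + \frac{(d\varphi)^2}{1-b^2}, \qquad \psi = \sqrt{1-b^2}, \\
    n = \frac{\xi - \nu V}{\psi}, \qquad \II = -\frac{\nu}{2\psi}\Lie_V\gamma = -\frac{\nu}{\psi}o_3.
\end{gathered}
\end{equation}

\begin{lemma} \label{lem:error}
    For all small $\epsilon$, the following hold.
    \begin{enumerate}[label=(\alph*)]
        \item The injectivity radius at each point is at least $cb$. Moreover $\Rm = \O(1+mb^{-2})$, $V = \O(b)$, and $|\xi| + |\nabla\xi| \leq C$.
        \item The tensors $\Ric - 4\hg$, $D$ and $\Lie_V\hg$ are $\O(m)$.
        \item In the inner region,
        \begin{align*}
            \hg = g_\epsilon + dx^2 + \O(b), \qquad D = o_1 + \O(mb), \qquad \Lie_V\hg = 2o_3 + \O(mb).
        \end{align*}
        The restriction of $\Ric - 4\hg$ to the slices is $S + \O(mb)$, where
        \begin{equation} \label{eq:S}
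        \begin{aligned}
            S ={}& (2\nu^2-1)m^2 g_\epsilon - 3o_1 - 2mQ^2\left( 2(e^1)^2 - (e^2)^2 - (e^3)^2 \right) \\
            &- 4\nu^2 m\left( m(e^0)^2 + (e^1)^2 - Q^2(e^2)^2 \right).
        \end{aligned}
        \end{equation}
    \end{enumerate}
\end{lemma}
\begin{proof}
    Outside the inner region, $\hg$ is a perturbation of the round metric of size $\O(\epsilon^4)$, and all assertions are clear. In the inner region, the statements about $\hg$, $\xi$, $V$, $D$ and $\Lie_V\hg$ are read off from \eqref{eq:ansatz} and Lemma \ref{lem:EH-identities}.

    For the curvature, fix a point of the inner region. Let $\delta$ be the value of $r$ there if $r \geq \epsilon$, and let $\delta = \epsilon$ otherwise. Thus $\delta$ is comparable to $b$. Divide $r$ and $\epsilon$ by $\delta$, and set $x = \delta y$. In the rescaled variables, $\delta^{-2}\hg$ becomes
    \begin{align*}
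        g^{\mu,\delta} = g_\epsilon + 2\delta\nu V^\flat dy + \delta^2\nu^2|V|^2dy^2 + \frac{\delta^2(d\varphi)^2}{1-\delta^2b^2} + (1-\delta^2b^2)\,dy^2,
    \end{align*}
    where $V^\flat$ and $|V|$ refer to $g_\epsilon$, and $\mu$ is the fourth power of the rescaled $\epsilon$. So $\mu$ is comparable to $m$.

    In the first case this is a smooth family of metrics near $\{r=1\}$, with parameters $(\mu,\delta)$ in a compact set, and it has constant curvature $\delta^2$ when $\mu=0$. In the second case $\mu=1$, and it is a family over a compact subset of $Z$ which depends smoothly on $\delta$. This proves the remaining statements in (a).

    The slices satisfy $\tr\II=0$. The Gauss and Codazzi equations, together with the variation formula for $\II$, therefore give
    \begin{gather}
        \Ric|_{\text{slice}} = \Ric(\gamma) - \frac{\nabla_\gamma^2\psi}{\psi} - \frac{\nu^2}{2\psi^2}\left( \Lie_V^2\gamma - \Lie_V\gamma \circ \Lie_V\gamma \right), \label{eq:ADM} \\
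        \Ric(n,\cdot)|_{\text{slice}} = \div_\gamma\II. \label{eq:codazzi}
    \end{gather}
    Let $P(\mu,\delta) = \Ric(g^{\mu,\delta}) - 4\delta^2g^{\mu,\delta}$. At $\delta=0$ the metric is a Ricci-flat product, so $P(\mu,0) = 0$. Replacing $\delta$ by $-\delta$ amounts to reflecting $y$, so only the mixed components of $\del_\delta P(\mu,0)$ can be nonzero. These vanish by \eqref{eq:codazzi}, because $\div o_3 = 0$. In the first case we also have $P(0,\delta) = 0$. In both cases, Taylor's theorem gives
    \begin{align*}
        P(\mu,\delta) = \delta^2P_2(\mu) + \O(\mu\delta^3), \qquad P_2(\mu) = \O(\mu).
    \end{align*}
    Scaling back proves $\Ric - 4\hg = \O(m)$.

    It remains to identify $P_2$ on the slices, using \eqref{eq:ADM}. To order $\delta^2$, the slice is the graph of $\delta\varphi$ in $Z \times \R$. By the Gauss equation and Lemma \ref{lem:EH-identities}, the first term of \eqref{eq:ADM} contributes
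    \begin{align*}
        &(\Delta\varphi)\nabla^2\varphi - \nabla^2\varphi \circ \nabla^2\varphi - \Rm(\cdot,\nabla\varphi,\nabla\varphi,\cdot) \\
        &\qquad = (3-m^2)g_\epsilon - 2o_1 - 2mQ^2\left( 2(e^1)^2 - (e^2)^2 - (e^3)^2 \right).
    \end{align*}
    The second term contributes $\nabla^2\varphi = g_\epsilon - o_1$. By \eqref{eq:EH-2}, the third contributes
    \begin{align*}
        2\nu^2m^2g_\epsilon - 4\nu^2m\left( m(e^0)^2 + (e^1)^2 - Q^2(e^2)^2 \right).
    \end{align*}
    Adding these and subtracting $4g_\epsilon$ gives \eqref{eq:S}.
\end{proof}

\subsection{The rate of the bubble}

Let $L$ be the self-adjoint operator
\begin{align} \label{eq:L-defn}
    Lh = \Delta h + 2\Rm(h) - \Ric \circ h - h \circ \Ric + 8h.
\end{align}
By Lemma \ref{lem:error}, $L$ differs from $\Delta + 2\Rm$ by a zeroth-order term of size $\O(m)$.

Fix a cutoff function $\chi_0(r)$ which equals $1$ for $r \leq 1/8$ and is supported in $\{r<1/4\}$. Define the linear functionals
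\begin{align}
    \ell(h) = \frac{1}{5\vol(M)}\int_M \tr h, \qquad c_i(h) = \frac{1}{2\pi^3\epsilon^4}\int_M \inner{h}{\chi_0o_i} \quad (i=1,3).
\end{align}
They are unchanged if $h$ is averaged over the circle action. Since $|o_i| \leq Cm$, integrating in $b$ gives, for any $\alpha \in \R$ and $\beta>0$,
\begin{align} \label{eq:c-bound}
    |h| \leq \epsilon^\alpha b^{-\beta} \quad \Longrightarrow \quad |c_i(h)| \leq C(\beta)\,\epsilon^{\alpha-\beta}.
\end{align}

\begin{lemma} \label{lem:projections}
    Up to errors bounded by $C\epsilon$, the values of $c_1$ and $c_3$ are
    \begin{align*}
        \begin{array}{c|ccc}
            & D & \Lie_V\hg & \Ric - 4\hg \\ \hline
            c_1 & 1 & 0 & 9/8 \\
            c_3 & 0 & 2 & 0
        \end{array}.
    \end{align*}
    Moreover, $|L(\chi_0o_i)| \leq Cmb^{-1}$ and $|\epsilon\del_\epsilon(\chi_0o_i)| \leq Cm$.
\end{lemma}
\begin{proof}
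    By \eqref{eq:c-bound}, terms of size $mb$ contribute at most $C\epsilon$. So we may compute with the leading terms in Lemma \ref{lem:error}(c), the product metric, and no cutoff. We have $\vol(SO(3)) = \pi^2$, and
    \begin{align*}
        \int_\epsilon^\infty m^2b^3\,db = \frac{\epsilon^4}{4}, \qquad \int_\epsilon^\infty m^3b^3\,db = \frac{\epsilon^4}{8}.
    \end{align*}
    Since $\inner{o_i}{o_j} = 4m^2\delta_{ij}$, this gives the first two columns. The tensor $S$ is diagonal, so $\inner{S}{o_3} = 0$. Using $m+Q^2=1$,
    \begin{align*}
        \inner{S}{o_1} = -12m^2 + 8m^2Q^2 + 4\nu^2m^2(m+1+Q^2) = (8\nu^2-4)m^2 - 8m^3.
    \end{align*}
    Its integral against $b^3\,db$ is $(2\nu^2-2)\epsilon^4 = \frac98\epsilon^4$. This gives the last column.

    On the product metric, $\Delta + 2\Rm$ annihilates $o_i = \O(m)$. As $\hg$ differs from this metric by $\O(b)$, we get $|L(\chi_0o_i)| \leq Cmb^{-1}$. The last bound follows by scaling.
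\end{proof}

Thus the projection of the equation $\del_\tau\hg = -2\Ric + 8\hg$ onto $o_1$ reads, to leading order,
\begin{align} \label{eq:rate}
    \frac{d}{d\tau}\log\epsilon^2 = 4-4\nu^2 = -\frac94.
\end{align}

\begin{remark} \label{rem:brieskorn}
    The manifold $M$ can be identified with the link of the singularity $w_1^2+w_2^2+w_3^2+w_4^p=0$ for $p = 4\nu = 5$, which is diffeomorphic to $\Sph^5$. The quantity $4-4\nu^2$ is negative exactly when $p>4$. This is the range in which the Lichnerowicz obstruction of \cite{gmsy} excludes Sasaki--Einstein metrics on these links. We do not use these facts.
\end{remark}

\section{The stability inequality for noninvariant tensors} \label{sec:charged}

The curvature of $\hg$ has size $\epsilon^{-2}$. Nevertheless, the energy $\calE$ controls derivatives along $\xi$ with constants independent of $\epsilon$.

\begin{proposition} \label{prop:charged}
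    For all small $\epsilon$, every smooth symmetric $2$-tensor $u$ on $(M,\hg_\epsilon)$ satisfies
    \begin{align*}
        \calE[u] \geq c\norm{\Lie_\xi u}_{L^2}^2 - C\norm{u}_{L^2}^2.
    \end{align*}
\end{proposition}
\begin{proof}
    We first claim that if $u$ is supported in the inner region, then
    \begin{align} \label{eq:inner-energy}
        \calE[u] \geq \norm{\nabla_n u}_{L^2}^2 - C\norm{u}_{L^2}^2.
    \end{align}
    Fix a slice $\Sigma$, and decompose $u = u' + 2\alpha n^\flat + f(n^\flat)^2$, where $u'$ and $\alpha$ are tangential. By \eqref{eq:slices}, we have $|\II| \leq C$ and $|\nabla^\gamma\II| \leq Cb^{-1}$. Since $\gamma - g_\epsilon = \O(b^2)$, we also have
    \begin{align} \label{eq:gamma-curvature}
        |W^+(\gamma)| + |{\Ric}(\gamma)| \leq C.
    \end{align}

    Let $\nabla^\top$ denote covariant differentiation in directions tangent to $\Sigma$, and let $*$ denote contractions with constant coefficients. The tangential components of $\nabla^\top u$ are $\nabla^\gamma u' + \II * \alpha$. Its mixed components differ from $\nabla^\gamma\alpha$ by at most $C|u|$, and each occurs twice. Hence
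    \begin{align} \label{eq:gradient-split}
        |\nabla^\top u|^2 \geq |\nabla^\gamma u'|^2 + \nabla^\gamma u' * \II * \alpha + |\nabla^\gamma\alpha|^2 - C|u|^2.
    \end{align}
    By the Gauss equation, the tangential components of $\Rm$ differ from $\Rm(\gamma)$ by a bounded term. By the Codazzi equation, those with one normal index are bounded by $Cb^{-1}$. Those with two normal indices are bounded, because $\Ric$ and $\Ric(\gamma)$ are. Therefore
    \begin{align} \label{eq:curvature-split}
        \inner{\Rm(u)}{u} \leq \inner{\Rm_\gamma(u')}{u'} + Cb^{-1}|\alpha||u| + C|u|^2.
    \end{align}

    Integrate \eqref{eq:gradient-split} and \eqref{eq:curvature-split} over $\Sigma$, and integrate the cross-term in \eqref{eq:gradient-split} by parts. Lemma \ref{lem:weitzenbock} and \eqref{eq:gamma-curvature} apply to $u'$, so
    \begin{align*}
        &\int_\Sigma \left( |\nabla^\top u|^2 - 2\inner{\Rm(u)}{u} \right) \\
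        &\qquad \geq \int_\Sigma \left( |\nabla^\gamma\alpha|^2 - C|u|\left( |\nabla^\gamma\alpha| + b^{-1}|\alpha| \right) - C|u|^2 \right) \geq -C\int_\Sigma |u|^2.
    \end{align*}
    In the last step we used \eqref{eq:hardy} for $f=|\alpha|$, and the uniform equivalence of $\gamma$ and $g_\epsilon$.

    The volume form of $\hg$ is $\psi\,dx\,\mathrm{dvol}_\gamma$, and $\Delta_\gamma\sqrt{\psi}$ is bounded. Applying the last inequality to $\sqrt{\psi}\,u$ and integrating in $x$ proves \eqref{eq:inner-energy}.

    For general $u$, let $\phi_1 = \cos\vartheta(b)$ and $\phi_2 = \sin\vartheta(b)$. Here $\vartheta$ is a fixed smooth nondecreasing function with $\vartheta(b) = b$ for $b \leq 1/10$, and $\vartheta(b) = \pi/2$ for $b \geq 1/5$. These functions have bounded gradients, $\phi_1$ is supported in the inner region, and $\phi_2$ is comparable to $b$. In particular $\phi_2^2|{\Rm}| \leq C$. Thus
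    \begin{align*}
        \calE[u] &= \calE[\phi_1u] + \calE[\phi_2u] - \int_M \left( |\nabla\phi_1|^2 + |\nabla\phi_2|^2 \right)|u|^2 \\
        &\geq \tfrac12\norm{\phi_1\nabla_nu}_{L^2}^2 + \tfrac12\norm{\phi_2\nabla u}_{L^2}^2 - C\norm{u}_{L^2}^2.
    \end{align*}
    Finally, $\xi = \psi n + \nu V$ in the inner region, so Lemma \ref{lem:error}(a) gives
    \begin{align*}
        |\Lie_\xi u| \leq C\left( \phi_1|\nabla_nu| + \phi_2|\nabla u| + |u| \right)
    \end{align*}
    on all of $M$. The proposition follows.
\end{proof}

\section{The linear estimate for invariant tensors} \label{sec:neutral}

We now let $\epsilon$ depend on a time variable $\tau$. Then $\hg$, $b$, $L$, $\ell$ and $c_i$ also depend on $\tau$. We write
\begin{align}
    \lambda = \frac{d}{d\tau}\log\epsilon^2, \qquad w = \frac{\epsilon^3}{b}.
\end{align}
The weight $w$ has size $\epsilon^2$ on the bubble and $\epsilon^3$ far from it.

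We first recall the spectrum of $L$ on the unit sphere $\Sph^5$. There $8-L$ is the Lichnerowicz Laplacian. By \cite{boucetta}, its eigenvalues on symmetric $2$-tensors are $0$ on multiples of the metric, $5$ on products of the metric with linear functions, and at least $12$ on the orthogonal complement of these. No nonzero linear function is invariant under the flow of $\xi$. Hence every invariant tensor $H$ on $\Sph^5$ satisfies
\begin{align} \label{eq:sphere-gap}
    \int_{\Sph^5} \inner{LH - 12\ell(H)g_{\Sph^5}}{H} \leq -4\int_{\Sph^5} |H|^2.
\end{align}

\begin{proposition} \label{prop:neutral}
    There exist $K_0$ and $\epsilon_1>0$ with the following property. Suppose that $\epsilon: [0,\tau_1] \to (0,\epsilon_1]$ is $C^1$ and satisfies $|\lambda + \frac94| \leq \frac1{12}$. Let $h$ be an invariant classical solution of
    \begin{align} \label{eq:linear}
        \del_\tau h = Lh - 12\ell(h)\hg + F
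    \end{align}
    on $M \times [0,\tau_1]$. Assume that $|\nabla^jh| \leq wb^{-j}$ at $\tau=0$ for $j \leq 2$, and that for all $\tau$,
    \begin{align*}
        |F| \leq wb^{-2}, \qquad |c_1(h)| + |c_3(h)| \leq \epsilon^2.
    \end{align*}
    Then $|h| \leq K_0w$ on $M \times [0,\tau_1]$.
\end{proposition}
\begin{proof}
    Suppose not. Then there is a sequence of such solutions with $\epsilon(0) \to 0$ and $A := \max |h|/w \to \infty$. We suppress the index of the sequence. Let the maximum be attained at $(p_*,\tau_*)$, where $\tau_*>0$, and put $\epsilon_* = \epsilon(\tau_*)$.

    We have $|\ell(h)| \leq CA\epsilon^3 \leq CAw$. The $L^p$ estimates for \eqref{eq:linear}, in the interior and up to the initial time, bound $h/(Aw)$ in the scale-invariant $C^{1,\alpha}$ norm on parabolic balls of radius $cb$. This provides the compactness used below.

    \vspace*{1em}
    \noindent\textbf{Locating the maximum:}
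    \vspace*{1em}

    In the inner region, Lemma \ref{lem:error} and \eqref{eq:EH-1} give
    \begin{align*}
        (\del_\tau - \Delta)w \geq (1-Cb)wb^{-2}.
    \end{align*}
    If $p_*$ lies in this region, then by Kato's inequality we have at $(p_*,\tau_*)$
    \begin{align*}
        0 \leq (\del_\tau - \Delta)(|h| - Aw) \leq \left( -1 + Cb + Cm + A^{-1} \right)Awb^{-2}.
    \end{align*}
    So $b$ and $m$ cannot both be small there. After passing to a subsequence, either $b(p_*) \leq C\epsilon_*$ or $b(p_*) \geq c$.

    \vspace*{1em}
    \noindent\textbf{The case $b(p_*) \leq C\epsilon_*$:}
    \vspace*{1em}

    Lift to $Z \times \R$, and rescale parabolically by $\epsilon_*$ about the time $\tau_*$. Since $\lambda$ is bounded, the metrics converge to the static metric $g_1 + dy^2$. The rescalings of $h/(A\epsilon_*^2)$ subconverge to a solution $H$ of $\del_tH = \Delta H + 2\Rm(H)$. This solution is independent of $y$, satisfies $|H| \leq b^{-1}$, and is nonzero at $t=0$.

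    If $\tau_*/\epsilon_*^2$ stays bounded, then $H$ has zero initial data. Being bounded, it vanishes, which is a contradiction. So $H$ is ancient, and Lemma \ref{lem:liouville} gives $H = \sum_i \alpha_io_i$.

    By \eqref{eq:mapping-torus}, the lift of an invariant tensor is preserved by right multiplication by $\bfk$. Hence $\alpha_2=0$. Next, $|H||o_i| \leq Cb^{-5}$ is integrable on $Z$, and the same bound holds along the sequence. By dominated convergence,
    \begin{align*}
        \alpha_i = \lim \frac{c_i(h(\tau_*))}{A\epsilon_*^2} = 0 \qquad (i=1,3).
    \end{align*}
    Thus $H=0$, a contradiction.

    \vspace*{1em}
    \noindent\textbf{The case $b(p_*) \geq c$:}
    \vspace*{1em}

    Away from $\{r=0\}$, the metrics converge to the round metric. The tensors $h(\tau_*+\tau)/(A\epsilon_*^3)$ subconverge to an invariant tensor $H(\tau)$, $\tau \leq 0$, which we lift to $\Sph^5 \setminus \{z_1=0\}$. It is nonzero at $\tau=0$. Since $\frac32|\lambda| \leq \frac72$,
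    \begin{align} \label{eq:outer-bound}
        |H| \leq e^{-7\tau/2}|z_1|^{-1}.
    \end{align}
    The functions $b^{-1}$ are uniformly integrable, so $\ell$ passes to the limit, and
    \begin{align*}
        \del_\tau H = LH - 12\ell(H)g_{\Sph^5}.
    \end{align*}

    The circle $\{z_1=0\}$ has codimension four. By \eqref{eq:outer-bound}, cutting off a test tensor at distance $\delta$ from it produces an error of order $\delta^{-2} \cdot \delta^{-1} \cdot \delta^4$. Hence the equation holds in the sense of distributions on $\Sph^5$, and $H$ is smooth.

    By \eqref{eq:sphere-gap}, $\norm{H(0)}_{L^2} \leq e^{4\tau}\norm{H(\tau)}_{L^2}$. If $\tau_*$ stays bounded, then $H(\tau) \to 0$ in $L^2$ as $\tau$ approaches the initial time, by dominated convergence. Otherwise $H$ is ancient, and \eqref{eq:outer-bound} shows that $e^{4\tau}\norm{H(\tau)}_{L^2} \leq Ce^{\tau/2} \to 0$ as $\tau \to -\infty$. In either case $H(0)=0$, a contradiction.
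\end{proof}

\section{The modulated flow} \label{sec:modulated}

\subsection{The equations}

For a metric $g = \hg + h$, let $\Xi^k = g^{ij}(\Gamma_{ij}^k - \hat{\Gamma}_{ij}^k)$ be its DeTurck vector field relative to $\hg$. We consider the following system for a metric $g(\tau)$ on $M$ and a positive function $\epsilon(\tau)$:
\begin{equation} \label{eq:system}
\begin{aligned}
    \del_\tau g &= -2\Ric(g) + \Lie_\Xi g + (8 - 12\ell(h))g - \tfrac12a_3\Lie_Vg, \\
    \lambda &= -\tfrac94 + a_1.
\end{aligned}
\end{equation}
Here $h = g - \hg_\epsilon$, $\lambda = \frac{d}{d\tau}\log\epsilon^2$, and
\begin{align}
    a_i = \epsilon^{-2}c_i(h) \qquad (i=1,3).
\end{align}
The first equation is Ricci flow up to rescaling and diffeomorphisms. The terms involving $\ell$, $a_1$ and $a_3$ are designed to damp, respectively, the overall scale of $g$, the scale of the bubble, and its rotation.

For prescribed functions $\epsilon$, $\ell$ and $a_3$ of $\tau$, the first equation is the usual strictly parabolic Ricci--DeTurck system with lower-order terms. The coupling is through three integrals involving no derivatives of $g$. The standard contraction argument therefore gives a unique short-time solution for smooth initial data. It continues as long as $\epsilon$ stays in a compact range and $h$ stays small in $C^0$ and bounded in $C^2$. By uniqueness, $\Z_N$-invariance is preserved.

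The standard expansion of the Ricci--DeTurck operator \cite{shi} gives
\begin{align} \label{eq:h-equation}
    \del_\tau h = Lh - 12\ell(h)\hg + F,
\end{align}
where
\begin{equation} \label{eq:F}
\begin{aligned}
    F &= -2(\Ric - 4\hg) - \lambda D - \tfrac12a_3\Lie_V\hg + \calN(h) - 12\ell(h)h - \tfrac12a_3\Lie_Vh, \\
    \calN(h) &= (g^{ab} - \hg^{ab})\nabla_a\nabla_bh + \nabla h * \nabla h + \Rm * h * h.
\end{aligned}
\end{equation}
The contractions in $\calN$ have coefficients depending smoothly on $h$.

\subsection{The main estimate}

\begin{theorem} \label{thm:modulated}
    There exist $K$, $N_0$ and $\epsilon_0>0$ with the following property. Let $N \geq N_0$ be coprime to $10$, and let $g_0$ be a smooth $\Z_N$-invariant metric on $M$ with
    \begin{align} \label{eq:initial}
        \norm{g_0 - \hg_{\epsilon_0}}_{C^4(\hg_{\epsilon_0})} < \epsilon_0^{20}.
    \end{align}
    Then the solution of \eqref{eq:system} with $g(0) = g_0$ and $\epsilon(0) = \epsilon_0$ exists for all $\tau \geq 0$. It satisfies $|\lambda + \frac94| \leq \frac1{12}$ and
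    \begin{align} \label{eq:main-estimate}
        |\nabla^jh| \leq C_Kwb^{-j} \quad (j \leq 2), \qquad |a_1| + |a_3| \leq C_K\epsilon, \qquad |\ell(h)| \leq C_K\epsilon^3,
    \end{align}
    where $C_K$ depends only on $K$.
\end{theorem}
\begin{proof}
    By Lemma \ref{lem:error}, there is a constant $C_0$ with $2|{\Ric} - 4\hg| + 3|D| \leq C_0m$. With $K_0$ from Proposition \ref{prop:neutral}, set
    \begin{align*}
        K = 2K_0(C_0+1) + 2.
    \end{align*}
    Below, $C_K$ denotes constants depending only on $K$, and $\epsilon_0$ is small in terms of $K$. Suppose that on an interval $[0,\tau_1]$,
    \begin{align} \label{eq:bootstrap}
        |h| \leq Kw, \qquad b|\nabla h| \leq 1, \qquad \epsilon \leq 2\epsilon_0.
    \end{align}
    These inequalities are strict at $\tau=0$. We will prove \eqref{eq:main-estimate} on $[0,\tau_1]$, and show that they remain strict.

    \vspace*{1em}
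    \noindent\textbf{Estimating derivatives:}
    \vspace*{1em}

    By \eqref{eq:bootstrap} and \eqref{eq:c-bound}, we have $|a_i| + |\lambda| \leq C_K$ and $|\ell(h)| \leq C_K\epsilon^3$. On a parabolic ball of radius $cb$, rescaled to unit size, the metrics $\hg$ have bounded geometry, and $w$ varies by a factor of at most $C_K$.

    On such a ball, we view \eqref{eq:h-equation} as a linear system for $h$. Its principal part $g^{ab}\nabla_a\nabla_b$ is a small perturbation of $\Delta$, and its lower-order coefficients are bounded by \eqref{eq:bootstrap}. Since $m \leq wb^{-2}$, its inhomogeneous terms are bounded by $C_Kw$ together with their spatial derivatives. Apply the $L^p$ estimates to this system and then to its first spatial derivative, using \eqref{eq:initial} near $\tau=0$. This gives
    \begin{align} \label{eq:derivatives}
        |\nabla^jh| \leq C_Kwb^{-j} \qquad (j \leq 2).
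    \end{align}
    In particular, $b|\nabla h| \leq C_K\epsilon^2 < 1$, and
    \begin{align} \label{eq:N-bound}
        |\calN(h)| \leq C_Kw^2b^{-2} \leq C_K\epsilon^2wb^{-2}, \qquad |\Lie_Vh| \leq C_Kw.
    \end{align}

    \vspace*{1em}
    \noindent\textbf{Estimating the modulation parameters:}
    \vspace*{1em}

    Apply $c_i$ to \eqref{eq:h-equation}. We estimate the terms using Lemma \ref{lem:projections} and \eqref{eq:c-bound}. Since $L$ is self-adjoint,
    \begin{align*}
        |c_i(Lh)| \leq C_K\epsilon^{-4}\int_M wmb^{-1} \leq C_K\epsilon.
    \end{align*}
    The terms $\calN(h)$, $\ell(h)g$ and $a_3\Lie_Vh$ contribute at most $C_K\epsilon^2$. So does the time dependence of the functional $c_i$ itself. The three remaining terms are given by the table in Lemma \ref{lem:projections}, and we obtain
    \begin{align*}
        \left| \frac{d}{d\tau}c_1(h) + \frac94 + \lambda \right| + \left| \frac{d}{d\tau}c_3(h) + a_3 \right| \leq C_K\epsilon.
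    \end{align*}
    Since $\frac94 + \lambda = a_1$, the functions $v_i = a_i/\epsilon = \epsilon^{-3}c_i(h)$ satisfy
    \begin{align*}
        \left| \frac{dv_i}{d\tau} + \left( \epsilon^{-2} + \tfrac32\lambda \right)v_i \right| \leq C_K\epsilon^{-2}.
    \end{align*}
    We have $|\lambda| \leq C_K \leq \frac13\epsilon^{-2}$, and $|v_i(0)| \leq 1$ by \eqref{eq:initial}. Hence $|v_i| \leq C_K$ on $[0,\tau_1]$. It follows that
    \begin{align} \label{eq:modulation}
        |a_i| \leq C_K\epsilon, \qquad |c_1(h)| + |c_3(h)| \leq \epsilon^2, \qquad \left| \lambda + \tfrac94 \right| \leq \tfrac1{12}.
    \end{align}
    This completes the proof of \eqref{eq:main-estimate} on $[0,\tau_1]$. It also shows that $\epsilon_0e^{-7\tau/6} \leq \epsilon \leq \epsilon_0$.

    \vspace*{1em}
    \noindent\textbf{Estimating the invariant part:}
    \vspace*{1em}

    Let $\bar{h}$ be the average of $h$ over the circle action. It solves \eqref{eq:linear}, with $F$ replaced by the average of \eqref{eq:F}. The first two terms in \eqref{eq:F} are together bounded by $C_0m \leq C_0wb^{-2}$. By \eqref{eq:N-bound} and \eqref{eq:modulation}, the others are bounded by $C_K\epsilon wb^{-2}$. Thus $|F| \leq (C_0+1)wb^{-2}$. Applying Proposition \ref{prop:neutral} to $\bar{h}/(C_0+1)$ gives
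    \begin{align} \label{eq:invariant-part}
        |\bar{h}| \leq K_0(C_0+1)w.
    \end{align}

    \vspace*{1em}
    \noindent\textbf{Estimating the noninvariant part:}
    \vspace*{1em}

    Let $u = \Lie_\xi h$. Since $\hg$ and $V$ are invariant, and $\ell(h),a_1,a_3$ depend only on $\tau$, differentiating \eqref{eq:h-equation} gives
    \begin{align*}
        \del_\tau u ={}& Lu + h * \nabla^2u + \nabla h * \nabla u + \left( \nabla^2h + \nabla h * \nabla h + \Rm * h \right) * u \\
        &- 12\ell(h)u - \tfrac12a_3\Lie_Vu.
    \end{align*}
    By \eqref{eq:derivatives}, we have $|\nabla^jh| \leq C_K\epsilon^{2-j}$ for $j \leq 2$, and $|{\Rm}||h| \leq C_K$. Moreover, $\nabla V$ and $\del_\tau\hg = \lambda D$ are bounded. Pairing with $u$ and integrating by parts, we get
    \begin{align*}
        \frac12\frac{d}{d\tau}\norm{u}_{L^2}^2 \leq -\calE[u] + C_K\epsilon^2\norm{\nabla u}_{L^2}^2 + C_K\norm{u}_{L^2}^2.
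    \end{align*}
    As $|{\Rm}| \leq C\epsilon^{-2}$, we have $\epsilon^2\norm{\nabla u}_{L^2}^2 \leq \epsilon^2\calE[u] + C\norm{u}_{L^2}^2$. Together with Proposition \ref{prop:charged}, this yields
    \begin{align*}
        \frac12\frac{d}{d\tau}\norm{u}_{L^2}^2 \leq -c\norm{\Lie_\xi u}_{L^2}^2 + C_K\norm{u}_{L^2}^2.
    \end{align*}

    The tensor $u$ is $\Z_N$-invariant and has zero average over the circle action. Its frequencies with respect to $\xi$ are therefore nonzero multiples of $N/2$, so
    \begin{align*}
        \norm{\Lie_\xi u}_{L^2} \geq \frac{N}{2}\norm{u}_{L^2}.
    \end{align*}
    None of the constants so far depends on $N$. We now choose $N_0$ such that $cN_0^2/4 - C_K \geq 100$. Using \eqref{eq:initial} and $\epsilon \geq \epsilon_0e^{-7\tau/6}$, we conclude that
    \begin{align} \label{eq:L2-small}
        \norm{h - \bar{h}}_{L^2} \leq 2\norm{u}_{L^2} \leq C\epsilon_0^{20}e^{-100\tau} \leq C\epsilon^{20}.
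    \end{align}

    Let $\beta = \max|h - \bar{h}| \leq 2K\epsilon^2$. Since $|\nabla(h - \bar{h})| \leq C_K\epsilon$, we have $|h - \bar{h}| \geq \beta/2$ on a ball of radius $\beta/(C_K\epsilon)$. After enlarging $C_K$, this radius is at most $c\epsilon$, so the ball has volume comparable to the fifth power of its radius. Then \eqref{eq:L2-small} gives $\beta^7 \leq C_K\epsilon^{45}$. Hence
    \begin{align} \label{eq:noninvariant-part}
        |h - \bar{h}| \leq C_K\epsilon^6 \leq w.
    \end{align}

    \vspace*{1em}
    \noindent\textbf{Combining the estimates and concluding:}
    \vspace*{1em}

    By \eqref{eq:invariant-part} and \eqref{eq:noninvariant-part}, $|h| \leq \frac12Kw$. All three inequalities in \eqref{eq:bootstrap} are therefore strict on $[0,\tau_1]$. By continuity, they hold as long as the solution exists. The bounds \eqref{eq:derivatives} and $\epsilon \geq \epsilon_0e^{-7\tau/6}$ then show that it exists for all time.
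\end{proof}

\section{Conclusion: stable Type II singularities} \label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
    Let $N_0$ and $\epsilon_0$ be as in Theorem \ref{thm:modulated}, and fix $N \geq N_0$ coprime to $10$. Let $\calU$ be the set of smooth metrics on $M_N$ whose lifts to $M$ satisfy \eqref{eq:initial}. This set is open in $C^4$, and it contains the quotient of $\hg_{\epsilon_0}$.

    Given a metric in $\calU$, let $(g,\epsilon)$ be the corresponding solution of \eqref{eq:system}, regarded on $M_N$. Let $\Phi_\tau$ be the flow of $-\Xi + \frac12a_3V$, and set
    \begin{align*}
        s(\tau) = \exp\left( -\int_0^\tau (8 - 12\ell(h)) \right), \qquad t(\tau) = \int_0^\tau s, \qquad G(t) = s\,\Phi_\tau^*g(\tau).
    \end{align*}
    Then $G$ is the Ricci flow with the given initial metric, defined on $[0,T)$ with $T = \int_0^\infty s$.

    Since $\epsilon$ decays exponentially, \eqref{eq:main-estimate} shows that $a_1$ and $\ell(h)$ are integrable in $\tau$. Hence $T<\infty$, and there are constants $A_1,A_2>0$ such that as $\tau \to \infty$,
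    \begin{align} \label{eq:asymptotics}
        \epsilon^2 \sim A_1e^{-9\tau/4}, \qquad 8(T-t) \sim s \sim A_2e^{-8\tau}.
    \end{align}

    By \eqref{eq:main-estimate} and Lemma \ref{lem:error}, the curvature tensors of $g$ and $\hg$ differ by a bounded term. So $\Ric(g)$ is bounded, and $\epsilon^2\max|{\Rm}_g|$ converges to the maximum of the curvature of $g_1$. Therefore $(T-t)|{\Ric}_G|$ is bounded, and for some $A_3,A_4>0$,
    \begin{align*}
        \max|{\Rm}_{G(t)}| \sim \frac{A_3}{s\epsilon^2} \sim A_4(T-t)^{-(8+9/4)/8} = A_4(T-t)^{-41/32}.
    \end{align*}
    In particular, $T$ is the maximal time of existence. This proves (a).

    As $\epsilon \to 0$, the metrics $\hg_\epsilon$ on $M_N$ converge to $\Sph^5/\Gamma_N$ in the Gromov--Hausdorff sense, and smoothly away from $\{r=0\}$. Also $h \to 0$ uniformly, and smoothly away from $\{r=0\}$ by interior estimates. Together with \eqref{eq:asymptotics}, this proves (b).

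    For (c), consider a singularity model obtained at times $\tau_i \to \infty$, and let $\rho_i$ be the length scale of the blowup, measured with respect to $g(\tau_i)$. The metrics $g(\tau_i)$ have bounded diameter and unbounded curvature, so a complete smooth limit can only exist if $\rho_i \to 0$. The Ricci bound in (a) then shows that the model is Ricci-flat and static.

    Since the model is nonflat, there are points within distance $C\rho_i$ of the basepoints at which $|{\Rm}_g| \geq c\rho_i^{-2}$. At these points $\epsilon \leq b \leq C\rho_i$. Thus the set $\{r=0\}$ also lies within distance $C\rho_i$ of the basepoints. The curvature there is comparable to $\epsilon^{-2}$, so $\epsilon(\tau_i)$ is comparable to $\rho_i$. By Lemma \ref{lem:error}(c) and \eqref{eq:main-estimate}, the metrics $\epsilon^{-2}g$, pointed on $\{r=0\}$, converge to $(Z \times \R, g_1 + dy^2)$. This identifies the model.

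    Conversely, the maxima of the curvature lie within distance $C\epsilon$ of $\{r=0\}$. By (a), Shi's estimates \cite{shi} and Hamilton's compactness theorem, the rescaled flows pointed there subconverge smoothly to a singularity model. This proves (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:not-generic}]
    The manifolds $M_N$ have distinct fundamental groups, and $\calU$ is open in the $C^\infty$ topology. The first assertion follows from Theorem \ref{thm:main}(a). The second follows from Theorem \ref{thm:main}(c), since a complete scalar-flat shrinking soliton is flat.
\end{proof}

\end{document}
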